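\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\numberwithin{equation}{section}

\newcommand{\Sph}{\mathbb S^2}
\newcommand{\C}{\mathbb C}
\newcommand{\chat}{\hat{\mathbb C}}
\newcommand{\Teich}{\operatorname{Teich}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\cMod}{\overline{\operatorname{Mod}}}
\newcommand{\Map}{\operatorname{MCG}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\lnorm}[1]{|#1|_{\log}}
\newcommand{\eps}{\varepsilon}

\begin{document}

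\begin{center}
{\bf Obstructions and the topology of deformation spaces\\ of rational functions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\bf Abstract}
\end{center}
We extend Thurston obstructions to partially postcritically finite branched covers and show that an unobstructed deformation space is contractible. A non-empty one-dimensional deformation space is a disk if it is unobstructed, and a disjoint union of infinitely many disks otherwise. In every higher dimension, even the connected components can fail to be contractible.

\section{Introduction}

Relations between critical orbits cut out algebraic families of rational maps whose global topology is still poorly understood. The standard examples are J.~Milnor's curves $\Per_n$ of quadratic maps with a critical point of period $n$ \cite{Mi}. We write $\Per_n'$ for the part of $\Per_n$ where the second critical value is outside the critical cycle.

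A.~Epstein \cite{Ep} lifted such families to Teichm\"uller space. To a branched cover $f\colon(\Sph,A)\to(\Sph,B)$ with $A\subset B$ he associated the deformation space $\Def(f,A,B)\subset\Teich(B)$. Apart from flexible Latt\`es examples, which we exclude throughout, it is empty or a complex manifold of dimension $\#B-\#A$. He asked if it is always contractible.

T.~Firsova, J.~Kahn and N.~Selinger \cite{FKS} found, for each $n\ge4$, a map in $\Per'_n$ whose deformation space is not contractible. E.~Hironaka and S.~Koch \cite{HK} showed that for $n=4$ it has infinitely many components. Hironaka \cite[Problem 1.1]{Hi} then asked for a necessary and sufficient condition for connectedness. These results also leave open whether the individual components are always contractible.

Sections \ref{sec:background} and \ref{sec:def} collect the tools we need. In Section \ref{sec:obs} we define \emph{obstructions} for the triple $(f,A,B)$. The notion is purely topological. The basic example is a multicurve on $(\Sph,B)$ whose curves remain essential and distinct relative to $A$, and whose Thurston matrix has spectral radius at least $1$. In general an obstruction is a measured lamination. In Sections \ref{sec:one} and \ref{sec:contr} we answer the questions of Epstein and Hironaka in dimension one, for all degrees and all critical portraits.

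\begin{thmA}
Let $\#B-\#A=1$. If $(f,A,B)$ has no obstruction, then $\Def(f,A,B)$ is a disk. If it has an obstruction, then $\Def(f,A,B)$ is empty or a disjoint union of infinitely many disks.
\end{thmA}

The first half holds in all dimensions. For $A=B$ it is a form of W.~Thurston's existence theorem \cite{DH}.

\begin{thmB}
If $(f,A,B)$ has no obstruction, then $\Def(f,A,B)$ is non-empty and contractible.
\end{thmB}

In Section \ref{sec:examples} we apply these theorems. For \emph{every} $f\in\Per_n'$ with $n\ge4$, and for the analogous bicritical maps of any degree, the deformation space consists of infinitely many disks. In contrast, marking superattracting cycles of a polynomial gives a contractible deformation space. In Section \ref{sec:higher} we show that dimension one is the only positive dimension in which the components must be contractible.

\begin{thmC}
For each $k\ge2$ there is a $k$-dimensional deformation space, with all marked points postcritical, that has a component with $H_{k-1}(\,\cdot\,;\mathbb Q)\neq0$. There is such a space of dimension two that consists of quadratic rational maps and has no simply connected component.
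\end{thmC}

We do not prove the converse of Theorem B in dimensions greater than one; see Question \ref{q}.

The closest earlier work is the monograph of M.~Rees \cite{Re} on one-parameter families of quadratic maps. For those families she proved that the inclusion into the space of branched covers is injective on $\pi_1$, which means that the components of the deformation space are disks. Our statement on quadratic $\Per_n'$ can also be obtained by combining her theorem with \cite{FKS} and a theorem of L.~Bartholdi \cite{Ba}. Our proof that components are disks is different and works in every degree. In Section \ref{sec:contr} we borrow from \cite{Re} the idea of decreasing the distance between $f^*\tau$ and $i_*\tau$ by lifting Teichm\"uller deformations.

\section{Background. Notations.}\label{sec:background}

Let $P\subset\Sph$ be a finite set with at least three points.

\medskip
\noindent\begin{tabular}{|c|l|}
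\hline
$\Teich(P)$, $\Mod(P)$ & Teichm\"uller space and moduli space\\ \hline
$\cMod(P)$ & the Deligne--Mumford compactification\\ \hline
$\Map(P)$ & the pure mapping class group\\ \hline
$Q(x)$ & integrable quadratic differentials at $x\in\Teich(P)$\\ \hline
$E_P$ & the logarithmic cotangent bundle of $\cMod(P)$\\ \hline
$\|\cdot\|$, $\lnorm{\cdot}$ & the Teichm\"uller norm and the logarithmic norm\\ \hline
$\ML(P)$ & compactly supported measured laminations on $\Sph\setminus P$\\ \hline
\end{tabular}

\subsection{The logarithmic norm}
Consider a point of $\cMod(P)$ at which a multicurve $\Gamma$ is pinched. Near it there are coordinates $(t_\gamma,z_j)$, $\gamma\in\Gamma$, given by cross-ratios. The boundary is $\prod t_\gamma=0$, and the $z_j$ stay away from $0,1,\infty$. Up to a unit, $t_\gamma$ is the small cross-ratio of any four marked points that are split into two pairs by $\gamma$ and by no other curve of $\Gamma$. Put $\ell_\gamma=d\log t_\gamma$.

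The forms $\ell_\gamma$, $dz_j$ are a frame of $E_P$. The fiber of $E_P$ at a stable curve consists of the quadratic differentials with at most simple poles at the marked points and at most double poles, with matching residues, at the nodes. The integrable ones form the span of the $dz_j$. Convergence in $E_P$ gives locally uniform convergence on each component away from its special points, that is, the nodes and marked points. See \cite{HuK}.

Fix a smooth Hermitian metric on $E_P$. It defines a norm $\lnorm{\cdot}$ on covectors and vectors of $\Teich(P)$. In the coordinates $(\log t_\gamma,z_j)$ this metric is uniformly comparable to the Euclidean one and has bounded derivatives. Hence it is complete and has positive injectivity radius. By compactness, $\lnorm q$ is comparable to the integral of $|q|$ over the thick part of the surface.

A cross-ratio does not expand the Teichm\"uller metric when $\C\setminus\{0,1\}$ carries its hyperbolic metric. Thus $dz_j(\xi)=O(\|\xi\|)$ and $\ell_\gamma(\xi)=O(\|\xi\|\log|t_\gamma|^{-1})$. It follows that if $u$ is holomorphic in the $z_j$ and in some roots of the $t_\gamma$, then near the given point
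\begin{equation}\label{eq:schwarz}
du(\xi)=O(\|\xi\|),\qquad \lnorm\xi=O\Big(\|\xi\|+\sum_{\gamma}|\ell_\gamma(\xi)|\Big).
\end{equation}

\subsection{Measured laminations}
A differential $q\in Q(x)$ determines an element of $\ML(P)$: take its horizontal foliation and slit open the singular leaves, including those through marked points. By the Hubbard--Masur theorem \cite{HuM,Ga}, each $\Lambda\in\ML(P)$ comes from a unique $q_x(\Lambda)\in Q(x)$, and this correspondence is a homeomorphism depending continuously on $x$. We also use the \emph{Dirichlet principle} \cite{Ga,GL}: among all partial measured foliations that represent $\Lambda$, the foliation of $q_x(\Lambda)$ is the unique one of least Dirichlet integral, and this integral is $\|q_x(\Lambda)\|$.

Let $A\subset P$. We call $\Lambda\in\ML(P)$ \emph{tight} if, after the points of $P\setminus A$ are filled in, no complementary region is an unpunctured monogon, or a disk with at most one puncture bounded by a closed leaf. Collapsing the unpunctured bigons and the annuli between parallel closed leaves then gives a lamination $i_*\Lambda\in\ML(A)$. If $q$ has poles only in $A$, its lamination relative to $P$ is tight, and $i_*$ takes it to the lamination of $q$ relative to $A$.

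\section{Deformation spaces}\label{sec:def}

Let $f\colon\Sph\to\Sph$ be an orientation-preserving branched cover of degree $d\ge2$. Let $A\subset B$ be finite sets such that $\#A\ge3$ and $B$ contains $f(A)$ and the critical values. The points of $B\setminus A$ are called \emph{free}. We have the pull-back map $f^*$ and the forgetful map $i_*$ from $\Teich(B)$ to $\Teich(A)$, and
$$\Def=\Def(f,A,B)=\{\tau\in\Teich(B): f^*\tau=i_*\tau\}.$$
Each $\tau$ determines a rational map $g_\tau$ from the sphere $f^*\tau$ to the sphere $\tau$. The coderivatives of $f^*$ and $i_*$ are the push-forward $(g_\tau)_*$ and the inclusion. Neither map increases the Teichm\"uller norm.

For $\tau\in\Def$ put $\nabla q=q-(g_\tau)_*q$. The map $\nabla\colon Q(i_*\tau)\to Q(\tau)$ is injective unless $g_\tau$ is a flexible Latt\`es map \cite{DH,Ep}, a case we have excluded. So $\Def$ is a submanifold with conormal space $\nabla Q(i_*\tau)$.

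The classes in $\Map(B)$ that lift under $f$ to homeomorphisms fixing $A$ pointwise form a subgroup $H_f$ of finite index \cite{KPS}. Lifting and forgetting define homomorphisms $f^*,i_*\colon H_f\to\Map(A)$. An element on which they agree preserves $\Def$.

For a curve $\gamma$ on $(\Sph,B)$ and an essential (non-trivial, non-peripheral) curve $\delta$ on $(\Sph,A)$, we write $\gamma\sim\delta$ if they are isotopic relative to $A$. We put $T_{\delta\gamma}=\sum1/\deg(f|_{\gamma'})$, the sum being over the components $\gamma'\sim\delta$ of $f^{-1}(\gamma)$.

Suppose that $\tau^n$ converges in $\cMod(B)$, pinching a multicurve $\Delta$. The multicurve may depend on $n$, but along a subsequence its combinatorial data, such as the matrix $T$, do not. Along a further subsequence the maps $g_{\tau^n}$, with $f^{-1}(B)$ marked in the domain, converge to an admissible cover of stable curves \cite{HaM}. The sequences $f^*\tau^n$ and $i_*\tau^n$ pinch the multicurves $f^*\Delta$ and $i_*\Delta$, which consist of the essential classes relative to $A$ in $f^{-1}(\Delta)$ and in $\Delta$.

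A node of local degree $e$ over $\gamma$ has smoothing parameter $t_\gamma^{1/e}$, and forgetting points multiplies the parameters of the nodes that merge. So $t_\delta\circ f^*$ is $\prod t_\gamma^{T_{\delta\gamma}}$ times a unit. This unit and the other coordinates of $f^*$ are functions of the kind allowed in \eqref{eq:schwarz}. The same applies to $i_*$, and we get
\begin{equation}\label{eq:linear}
\begin{aligned}
\ell_\delta(df^*\eta)&=\sum_{\gamma\in\Delta}T_{\delta\gamma}\ell_\gamma(\eta)+O(\|\eta\|),\\
\ell_\delta(di_*\eta)&=\sum_{\gamma\sim\delta}\ell_\gamma(\eta)+O(\|\eta\|).
\end{aligned}
\end{equation}
In particular, $f^*$ and $i_*$ are Lipschitz for the logarithmic metrics.

\section{Obstructions}\label{sec:obs}

Let $\Lambda\in\ML(B)$. Denote by $\Lambda_j'$ the components of $f^{-1}(\Lambda)$, with the pulled-back measure. Each of them covers a component of $\Lambda$ with some degree $d_j$.

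\begin{definition}
A non-zero tight lamination $\Lambda\in\ML(B)$ is an \emph{obstruction} if there are weights $w_j\ge0$ such that
\begin{enumerate}
\item $\Lambda'=\sum w_j\Lambda_j'\in\ML(f^{-1}(B))$ is tight and $i_*\Lambda'=i_*\Lambda$;
\item $\sum d_jw_j^2\le1$, the sum being over the preimages of any one component of $\Lambda$.
\end{enumerate}
\end{definition}

Let $\Gamma$ be a multicurve on $(\Sph,B)$ whose curves are essential and pairwise non-isotopic relative to $A$. It has a square Thurston matrix $T_\Gamma=(T_{\delta\gamma})_{\delta,\gamma\in\Gamma}$. We call $\Gamma$ a \emph{Levy cycle} if its curves are cyclically ordered so that each has a preimage of degree one isotopic relative to $A$ to the preceding one. The sum of the curves of a Levy cycle is an obstruction, with weight $1$ on these preimages and $0$ on the others. More generally, we have the following.

\begin{lemma}\label{lem:multi}
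If $T_\Gamma$ has spectral radius at least $1$, then $\Gamma$ supports an obstruction.
\end{lemma}

\begin{proof}
After discarding curves we may assume that $T_\Gamma$ is irreducible, with leading eigenvalue $\rho\ge1$ and positive left and right eigenvectors $l$, $m$. Put $\Lambda=\sum m_\gamma\sqrt{l_\gamma}\,\gamma$. To a preimage of $\gamma$ that has degree $e$ and is isotopic to $\delta\in\Gamma$, give the weight $\sqrt{l_\delta/l_\gamma}/(e\rho)$. Give weight $0$ to the other preimages. The total mass on $\delta$ is $\rho^{-1}\sqrt{l_\delta}\sum_\gamma T_{\delta\gamma}m_\gamma=m_\delta\sqrt{l_\delta}$. The sum in (2) is $\sum_\delta l_\delta T_{\delta\gamma}/(l_\gamma\rho^2)=1/\rho$.
\end{proof}

Given a tight $\Lambda$ and $\tau\in\Teich(B)$, we may regard $q_{i_*\tau}(i_*\Lambda)$ as an element of $Q(\tau)$. The \emph{wall} of $\Lambda$ is the closed set
$$K_\Lambda=\{\tau\in\Teich(B): q_\tau(\Lambda)=q_{i_*\tau}(i_*\Lambda)\}.$$
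The next lemma adapts the length-area argument for the necessity of Thurston's condition.

\begin{lemma}\label{lem:wall}
The wall of an obstruction is disjoint from $\Def$.
\end{lemma}

\begin{proof}
Let $\tau\in K_\Lambda\cap\Def$, $g=g_\tau$ and $q=q_\tau(\Lambda)$. The components of $\Lambda$ correspond to the cylinders and minimal domains of $q$. Likewise each $\Lambda'_j$ corresponds to a domain $\Omega'_j$ of $g^*q$. Multiply the transverse measure of $g^*q$ by $w_j$ on $\Omega'_j$. By (1), the resulting partial foliation represents $i_*\Lambda$ relative to $A$. By (2), its Dirichlet integral is
$$\sum w_j^2\int_{\Omega_j'}|g^*q|\le\|q\|.$$
Since $q=q_{f^*\tau}(i_*\Lambda)$, the Dirichlet principle shows that this is the foliation of $q$. So $g^*q$ is a positive constant multiple of $q$ on an open set, and hence everywhere. Comparing norms gives $g^*q=d\cdot q$. Then $\nabla q=0$, a contradiction.
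\end{proof}

\section{Topology of one-dimensional deformation spaces}\label{sec:one}

In this section $B=A\sqcup\{v\}$.

\subsection{The components are disks}
Let $\Def_0$ be a component of $\Def$. The space $W=\Teich(B)/H_f$ is a finite cover of $\Mod(B)$, and $f^*$, $i_*$ descend to algebraic maps $W\to\Mod(A)$. The preimage in $\Teich(B)$ of the locus where these maps agree is the locally finite disjoint union of the closed sets $\{f^*\tau=h\,i_*\tau\}$, $h\in\Map(A)$. Hence $\Def_0$ covers a component $V$ of this locus. It is a smooth algebraic curve, closed in $W$, and
$$\pi_1(\Def_0)=\ker\big(\pi_1(V)\to\Map(B)\big).$$

Let $\overline V=V\cup S$ be the smooth completion. Normalize the marked points so that $v=\infty$ and two fixed points of $A$ are at $0$ and $1$. The positions $z_a$, $a\in A$, are then meromorphic functions on $\overline V$. For $p\in S$ let $e_p\ge0$ be the largest order of a pole of the $z_a$ at $p$. The number $e(V)=\sum e_p$ is the degree of the non-constant map $(z_a)\colon\overline V\to\mathbb P(\C^A/\C)$, so it is positive.

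\begin{lemma}\label{lem:degree}
$-\chi(V)\le e(V)$.
\end{lemma}

\begin{proof}
Pull $E_A$ and $E_B$ back to $\overline V$. Restriction of forms gives a map $r\colon E_B\to\Omega^1_{\overline V}(S)$. It is onto over $V$, because $V$ is immersed in $\Mod(B)$. It is onto at $p\in S$, because some $t_\gamma$ vanishes at $p$, so that $\ell_\gamma$ has a pole there.

The map $\nabla\colon E_A\to E_B$ is bounded in the logarithmic norms, so it extends holomorphically to $\overline V$. Over $V$ it is an isomorphism onto $\ker r$. Taking determinants, we get
$$\deg E_A\le\deg\ker r=\deg E_B+\chi(V).$$
The map $\cMod(B)\to\cMod(A)$ is the universal curve. The quotient of $E_B$ by the image of $E_A$ under its coderivative is the relative dualizing sheaf twisted by the marked points. This is the cotangent line at $v$ \cite{Kn}, which in turn is the pull-back of $\mathcal O(1)$ from $\mathbb P(\C^A/\C)$ \cite{Ka}. So $\deg E_B-\deg E_A=e(V)$.
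\end{proof}

The opposite bound is a Milnor--Wood inequality. We use the twist number $\omega$ of braids, also called the fractional Dehn twist coefficient \cite{Ma}. It is homogeneous and invariant under conjugation, and it satisfies $|\omega(\beta\beta')-\omega(\beta)-\omega(\beta')|\le1$. Multiplying by the full twist increases it by $1$. It vanishes on braids that fix an essential arc with ends on the boundary of the disk.

\begin{lemma}\label{lem:MW}
Let $\Sigma$ be a connected oriented surface of finite type, with positively oriented loops $c_p$ around its punctures. For every homomorphism $\rho$ from $\pi_1(\Sigma)$ to a braid group, $|\sum_p\omega(\rho(c_p))|\le\max(0,-\chi(\Sigma))$.
\end{lemma}

\begin{proof}
If $\beta_1\cdots\beta_m=1$ and $m\ge2$, then $\omega(\beta_1\cdots\beta_{m-1})=-\omega(\beta_m)$, so $|\sum\omega(\beta_j)|\le m-2$. For $m\le1$ the sum is zero. Apply this to the image of the relation $\prod_j a_j\cdot(b_ja_j^{-1}b_j^{-1})\cdot\prod_p c_p=1$. It has $2-\chi(\Sigma)$ factors, and the contributions of $a_j$ and $b_ja_j^{-1}b_j^{-1}$ cancel.
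\end{proof}

\begin{theorem}\label{thm:disk}
Every component of a one-dimensional deformation space is a disk. Moreover, $-\chi(V)=e(V)$.
\end{theorem}

\begin{proof}
The functions $z_a$ define a homomorphism $\rho$ from $\pi_1(V)$ to the braid group, which factors through $\Map(B)$. Let $t$ be a coordinate at $p\in S$. The functions $t^{e_p}z_a$ are holomorphic at $p$ and take at least two different values there. Their braid along a small circle is therefore supported in at least two disjoint disks, and has twist number zero. It differs from $\rho(c_p)$ by $e_p$ full twists. Thus $\omega(\rho(c_p))=-e_p$, and the two lemmas give $-\chi(V)=e(V)>0$.

We finish with a familiar argument for the injectivity of extremal surfaces (compare \cite{Ca}). Suppose that $\rho(c)=1$ for some $c\ne1$. By Scott's theorem \cite{Sc}, $c$ lifts to a curve homotopic to a simple one in a finite cover $V'$ of $V$. Both $e$ and $\chi$ are multiplied by the degree of the cover, so $e(V')=-\chi(V')>0$.

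Cut $V'$ along the simple curve and glue in two disks. We get one or two surfaces $\Sigma_j$, and $\rho$ descends to each of them. Since the curve does not bound a disk, Lemma \ref{lem:MW} gives
$$e(V')\le\sum_j\max(0,-\chi(\Sigma_j))<-\chi(V'),$$
a contradiction. So $\Def_0$ is the universal cover of the hyperbolic surface $V$.
\end{proof}

\subsection{Obstructions disconnect}
The fiber of $i_*$ over $x\in\Teich(A)$ is the universal cover of the punctured sphere $x$, and we write $\tau=(x,\tilde v)$. The kernel of $\Map(B)\to\Map(A)$ is $\pi=\pi_1(\Sph\setminus A,v)$. It acts on each fiber by deck transformations.

\begin{lemma}\label{lem:N}
The group $N=\pi\cap\ker(f^*\colon H_f\to\Map(A))$ preserves $\Def$. Its limit set in each fiber is the whole circle at infinity.
\end{lemma}

\begin{proof}
Both $f^*$ and $i_*$ are trivial on $N$, so $N$ preserves $\Def$. The group $H_f$ contains a free abelian group of rank $\#B-3$, while abelian subgroups of $\Map(A)$ have rank at most $\#A-3$ \cite{BLM}. Hence $\ker f^*\ne1$.

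If $N$ were trivial, the normal subgroups $\ker f^*$ and $\pi\cap H_f$ of $H_f$ would commute. Roots in $\pi$ are unique, so $\ker f^*$ would centralize $\pi$. This is impossible, since $\Map(B)$ acts faithfully on $\pi$. Thus $N$ is a non-trivial normal subgroup of the lattice $\pi\cap H_f$, and has the same limit set.
\end{proof}

\begin{theorem}\label{thm:infinite}
If there is an obstruction $\Lambda$, then $\Def$ is empty or has infinitely many components.
\end{theorem}

\begin{proof}
Let $\mathcal T$ be the $\mathbb R$-tree dual to the lift of $i_*\Lambda$ to the universal cover of $\Sph\setminus A$. For each $x$, it is canonically the leaf space of the lifted foliation of $q_x(i_*\Lambda)$. Sending $(x,\tilde v)$ to the leaf through $\tilde v$ defines a continuous map $u\colon\Teich(B)\to\mathcal T$.

Lift $\Lambda$ to the same cover. Its complementary region that contains the base point over $v$ determines a point $o\in\mathcal T$. By tightness this region has at least two boundary leaves, so $\mathcal T\setminus\{o\}$ is disconnected.

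We claim that $u^{-1}(o)\subset K_\Lambda$. Let $u(x,\tilde v)=o$. Slit open the singular leaves of $q_x(i_*\Lambda)$ and the leaf through $v$. The result is $i_*\Lambda$ opened at $o$, so an isotopy relative to $A$ carries it to $\Lambda$. The lifted isotopy takes $\tilde v$ into the region corresponding to $o$. Inside this region we can push it to the base point without moving any leaf. So the two laminations agree relative to $B$, which proves the claim. By Lemma \ref{lem:wall}, $u$ omits $o$ on $\Def$.

Suppose that $\Def$ has finitely many components, and let $(x,\tilde v)$ lie in one of them. This component is preserved by a subgroup $N'$ of finite index in $N$. Choose two non-singular leaves in the fiber over $x$ that lie in different components of $\mathcal T\setminus\{o\}$. Each has two distinct ends at infinity, and cuts off a half-plane that $u$ maps into the same component as the leaf. By Lemma \ref{lem:N} the orbit $N'\tilde v$ enters both half-planes. So $u$ takes the value $o$ on our component of $\Def$, a contradiction.
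\end{proof}

Theorem A follows from Theorems \ref{thm:disk} and \ref{thm:infinite} together with Theorem B.

\section{Unobstructed deformation spaces, contractibility}\label{sec:contr}

In this section there is no obstruction, and the number of free points is arbitrary. We assume that $\#A\ge4$, since otherwise $\Def=\Teich(B)$. Let $F(\tau)$ be the Teichm\"uller distance and $D(\tau)$ the logarithmic distance between $i_*\tau$ and $f^*\tau$. Both vanish exactly on $\Def$. We construct two deformations. The first makes $D$ bounded without increasing $F$. The second decreases $F$ where $D$ is bounded.

We shall meet multicurves $\Delta$ on $(\Sph,B)$ with $f^*\Delta=i_*\Delta$; these are the \emph{equalizing} multicurves of \cite{FKS}.

\begin{lemma}\label{lem:lyap}
Let $f^*\Delta=i_*\Delta=\Gamma$. For a choice $\sigma$ of one curve $\sigma(\delta)\sim\delta$ in $\Delta$ for each $\delta\in\Gamma$, the matrix $T_\sigma=(T_{\delta,\sigma(\delta')})$ has spectral radius less than $1$. There are numbers $l_\delta\ge1$ such that $(lT)_\gamma\le l_\delta-1$ whenever $\gamma\in\Delta$ and $\gamma\sim\delta$.
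\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{lem:multi}. The row vector $l^\sigma=\mathbf 1\sum_{m\ge0}T_\sigma^m$ satisfies $l^\sigma=\mathbf1+l^\sigma T_\sigma$. Take $l=l^\sigma$ with the largest sum of entries. If $(lT)_\gamma>l_\delta-1$ for some $\gamma\sim\delta$, replace $\sigma(\delta)$ by $\gamma$. The new choice $\sigma'$ satisfies $\mathbf1+lT_{\sigma'}\ge l$, strictly in one entry. Iterating gives $l^{\sigma'}\ge l$ and $l^{\sigma'}\ne l$, a contradiction.
\end{proof}

\subsection{Lifting paths}
A tangent vector $\xi\neq0$ at $i_*\tau$ is represented by a unique Beltrami differential $\mu=\|\xi\|\,\bar q/|q|$ with $q\in Q(i_*\tau)$. Let $\hat\xi$ be the tangent vector at $\tau$ represented by $\mu$, and put $\hat0=0$. Then $di_*\hat\xi=\xi$ and $\|\hat\xi\|=\|\xi\|$.

Every piecewise $C^1$ path $x(t)$ in $\Teich(A)$ has a unique lift $\tau(t)$ with a given initial point and with $\tau'=\widehat{x'}$. Indeed, the marked points have to follow the normalized vector field $X_t$ on the sphere with $\bar\partial X_t=\mu_t$. This field depends continuously on $(x(t),x'(t))$ and has modulus of continuity $r\log(1/r)$. By Osgood's theorem its trajectories are unique, do not collide, and depend continuously on the data.

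\begin{lemma}\label{lem:lift}
Suppose that $\tau$ tends to a point of $\cMod(B)$ at which $\Delta$ is pinched. If $\gamma\in\Delta$ is not essential relative to $A$, then $\ell_\gamma(\hat\xi)=O(\|\xi\|)$. For $\delta\in i_*\Delta$,
$$\sum_{\gamma\sim\delta}|\ell_\gamma(\hat\xi)|=|\ell_\delta(\xi)|+O(\|\xi\|).$$
\end{lemma}

\begin{proof}
Put marked points from the two sides of $\gamma$ at $0$ and $\infty$. If $\gamma$ is inessential, arrange that the side of $0$ contains no point of $A$ other than $0$. For the curves $\gamma\sim\delta$, use the same two points of $A$. Let $b$ be the marked point of largest modulus on the side of $0$, and $b'$ that of smallest modulus on the other side. Then $t_\gamma$ is $b/b'$ times a unit, and
\begin{align*}
d\log(b/b')(\hat\xi)&=-\frac1\pi\iint\mu\Big(\frac1{z(z-b)}-\frac1{z(z-b')}\Big)\\
&=-\frac1\pi\iint_{|b|<|z|<|b'|}\frac{\mu}{z^2}+O(\|\xi\|).
\end{align*}
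Writing $q=\phi(z)\,dz^2/z^2$, we obtain
$$\ell_\gamma(\hat\xi)=-\frac{\|\xi\|}{\pi}\int_{|b|}^{|b'|}\int_0^{2\pi}\frac{\bar\phi}{|\phi|}(re^{i\theta})\,d\theta\,\frac{dr}r+O(\|\xi\|).$$

The rational function $\phi$ has bounded degree. On the circle $|z|=r$, replace each factor $z-c$ of its numerator and denominator by $z$ if $|c|<r$, and by $-c$ otherwise. Each replacement changes the phase by $O(\min(|c|/r,r/|c|))$, which has bounded integral against $dr/r$. We are left with a monomial $c_rz^{n(r)}$, where $n(r)$ counts the zeros minus the poles of $\phi$ in $|z|<r$. Its phase has mean zero unless $n(r)=0$.

In the inessential case, $\phi$ vanishes at $0$ and has no pole in $|z|<|b'|$. So $n(r)\ge1$, which gives the first claim. The annuli of the curves $\gamma\sim\delta$ lie in one round annulus without poles of $\phi$. There $n(r)$ is non-decreasing, so it vanishes on at most one interval, and $c_r$ is constant on this interval. Up to $O(\|\xi\|)$, the numbers $\ell_\gamma(\hat\xi)$ thus have the same argument. By \eqref{eq:linear} their sum is $\ell_\delta(\xi)+O(\|\xi\|)$.
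\end{proof}

\begin{lemma}\label{lem:delay}
For each $L$ there is $R$ with the following property. If $0<c\le L$, every compact subset of $\{F\le c\}$ can be moved into $\{F\le c,\ D\le Rc\}$ by a homotopy of $\Teich(B)$ that fixes $\Def$ pointwise.
\end{lemma}

\begin{proof}
Given $\tau$, let $x(t)$, $0\le t\le1$, be the Teichm\"uller geodesic from $i_*\tau$ to $f^*\tau$, and let $\tau(t)$ be its lift starting at $\tau$. Continue both paths to all $t\ge0$ by setting $x(t+1)=f^*\tau(t)$ and lifting. They depend continuously on $\tau$, and are constant if $\tau\in\Def$. Their Teichm\"uller speed is at most $F(\tau)$, so $F(\tau(t))\le F(\tau)$.

Fix a non-integer $t$, and put $\tau_j=\tau(t+j)$, $\xi_j=x'(t+j)$. If $F(\tau)\le L$, then
\begin{equation}\label{eq:chain}
i_*\tau_{j+1}=f^*\tau_j,\qquad d_{\Teich}(\tau_j,\tau_{j+1})\le L,\qquad \xi_{j+1}=df^*\hat\xi_j .
\end{equation}
We claim that there is $M=M(L)$ such that every sequence satisfying \eqref{eq:chain} has
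\begin{equation}\label{eq:half}
\lnorm{\xi_M}\le\tfrac12\max_{0\le j<M}\lnorm{\xi_j}+M\|\xi_0\|.
\end{equation}

Otherwise take a counterexample for each $M=n$, rescale the vectors and shift the indices. We get sequences $(\tau^n_j,\xi^n_j)$, $-n\le j\le0$, with
$$\lnorm{\xi^n_j}\le1,\qquad \lnorm{\xi_0^n}\ge\tfrac12,\qquad \|\xi_j^n\|\le1/n.$$
We may assume that $\tau_j^n$ converges in $\cMod(B)$ for each $j$. Since $\tau_j^n$ and $\tau^n_{j+1}$ are a bounded distance apart, they pinch the same multicurve $\Delta$. By \eqref{eq:chain}, $\Delta$ is equalizing. Take $l$ from Lemma \ref{lem:lyap}, and $\kappa<1$ with $l_\delta-1\le\kappa l_\delta$ for all $\delta$. Along a subsequence the limits
$$y_j=\lim_n\sum_{\delta\in i_*\Delta}l_\delta|\ell_\delta(\xi^n_j)|$$
exist, and they are bounded in $j$. By \eqref{eq:linear} and Lemmas \ref{lem:lyap} and \ref{lem:lift}, $y_{j+1}\le\kappa y_j$. Hence $y_0=0$. By \eqref{eq:schwarz}, $\lnorm{\xi_0^n}\to0$. This contradiction proves \eqref{eq:half}.

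Now let $\tau$ range over the compact set. The logarithmic speed of $x$ on $[0,M]$ is uniformly bounded. By \eqref{eq:half}, its excess over $2Mc$ decays exponentially in $t$. For large $t$, the path $x|_{[t,t+1]}$ thus has logarithmic length at most $3Mc$. It joins $i_*\tau(t)$ to $f^*\tau(t)$, so we can take $R=3M$.
\end{proof}

\subsection{Absence of critical points at infinity}
Consider a sequence $\tau^n$ with $F(\tau^n)\to s<\infty$. Along a subsequence, $\tau^n$ pinches an equalizing multicurve and the maps $g_{\tau^n}$ converge to an admissible cover $g$. The spheres $i_*\tau^n$ and $f^*\tau^n$ converge to stable curves $X_0$ and $X_1$. The Teichm\"uller maps between them converge on each component, and the limit $\varphi\colon X_0\to X_1$ matches the components of the two curves.

\begin{lemma}\label{lem:limit}
Let $q_0^n\in Q(i_*\tau^n)$ and $q_1^n\in Q(f^*\tau^n)$ converge in $E_A$ to non-zero integrable differentials $q_0$ and $q_1$. Suppose that these have equal norms on matching components, and that the lamination of $q_1$ is $e^{s}$ times the $\varphi$-image of that of $q_0$. Then $\lnorm{(g_{\tau^n})_*q_1^n-q_0^n}$ does not tend to $0$.
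\end{lemma}

\begin{proof}
Suppose it does. The components of $X_1$ and $X_0$ are among those of the domain and the range of $g$, respectively. Extend $q_1$ and $q_0$ by zero to the remaining components. Then $g_*q_1=q_0$ and $\|q_1\|=\|q_0\|$, so there is no cancellation in the push-forward. Hence, if $q_1\ne0$ on a component $Y$, then $q_0\ne0$ on $g(Y)$, and $q_1|_Y$ is a positive multiple of $g^*q_0$.

Thus $g$ maps the set of components that support $q_1$ onto the set of those that support $q_0$. These sets have the same cardinality, so the map is a bijection. It follows that $g^*q_0=d_Yq_1$ on $Y$, where $d_Y=\deg g|_Y$.

Fix a large $n$, and identify the components, punctured at their special points, with subsurfaces of $\Sph$ by the marking $\tau^n$. Let $\Lambda\in\ML(B)$ be the union of the laminations of $q_0$. Give its preimage the weight $e^{-s}/\sqrt{d_Y}$ on each $Y$ that supports $q_1$, and the weight $0$ elsewhere. The resulting $\Lambda'$ is $e^{-s}$ times the lamination of $q_1$.

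Both $\Lambda$ and $\Lambda'$ are tight, because $q_0$ and $q_1$ have poles only at special points of $X_0$ and $X_1$. The Teichm\"uller maps respect the markings relative to $A$, so $i_*\Lambda'=i_*\Lambda$. The sums in condition (2) equal $e^{-2s}\le1$. Hence $\Lambda$ is an obstruction, contrary to our assumption.
\end{proof}

\begin{lemma}\label{lem:PS1}
For $0<c<L$ and $R>0$, $\lnorm{dF}$ is bounded away from zero on $\{c\le F\le L,\ D\le R\}$.
\end{lemma}

\begin{proof}
By Earle's formula \cite{Ea}, $F$ is $C^1$ off $\Def$ and $dF=\re((g_\tau)_*q_1-q_0)$. Here $q_0$ and $q_1$ are the initial and terminal differentials, of norm one, of the Teichm\"uller map from $i_*\tau$ to $f^*\tau$.

We first bound $\lnorm{q_0}$ from below. By the Hahn--Banach theorem, a tangent vector $\xi$ is represented by a Beltrami differential of size $O(\lnorm\xi)$ supported in the thick part. Integrate such differentials along a path of logarithmic length at most $R$. We get a $C$-quasiconformal map $h$, homotopic to the Teichm\"uller map and conformal outside the $\eps$-thick part $\Theta$ of $i_*\tau$. The constants $C$ and $\eps$ depend only on $R$. Let $K_h$ be the pointwise dilatation of $h$. The Reich--Strebel inequality \cite{Ga} gives
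$$e^{2c}\le\int K_h|q_0|\le1+C\int_\Theta|q_0|,$$
which is the required bound.

Now suppose that $\lnorm{dF}\to0$ along a sequence. Along a subsequence $q_0$ and $q_1$ converge in $E_A$. The limits are integrable by Fatou's lemma, and the first is non-zero. A Teichm\"uller map takes the area form $|q_0|$ to $|q_1|$, and the lamination of $-q_1$ is $e^{F}$ times the image of that of $-q_0$. These properties pass to the limit on each component. This contradicts Lemma \ref{lem:limit}, applied to $-q_0$ and $-q_1$.
\end{proof}

\begin{lemma}\label{lem:PS2}
For small $\eps>0$, the set $\{D<\eps\}$ deformation retracts onto $\Def$.
\end{lemma}

\begin{proof}
Where $D$ is small and positive, it is smooth and $dD=\re((g_\tau)_*q_1-q_0)$. Now $q_0$ and $q_1$ are the unit covectors at the ends of the shortest logarithmic geodesic from $i_*\tau$ to $f^*\tau$.

Suppose that $D\to0$ and $\lnorm{dD}\to0$ along a sequence. Then $X_0=X_1$, $\varphi$ is the identity, and $q_0$, $q_1$ have a common limit $q\ne0$ in $E_A$. Let $r_\delta$ be the coefficient of $\ell_\delta$ in $q$. Comparing the coefficients of the $\ell_\gamma$ in the limit, we get $rT_\sigma=r$ from \eqref{eq:linear}. So $r=0$ by Lemma \ref{lem:lyap}, and $q$ is integrable. This contradicts Lemma \ref{lem:limit} with $s=0$.

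Hence $\lnorm{dD}\ge\eta>0$ on $\{0<D<\eps\}$ for some $\eps$. Every downward gradient line of $D$ in this set reaches $\Def$ within length $D/\eta$. These lines define the retraction.
\end{proof}

\begin{proof}[Proof of Theorem B]
Consider a map of a closed ball of any dimension, possibly zero, into $\Teich(B)$ that takes the boundary into $\Def$. Choose $L$ larger than the maximum of $F$ on its image, and take $R$ from Lemma \ref{lem:delay}. Let $c$ be the infimum of $\max F$ over all maps homotopic to the given one relative to the boundary.

Suppose that $c>0$. By Lemma \ref{lem:PS1} and a partition of unity, there are $\eta>0$ and a smooth vector field $Z$ with $\lnorm Z\le1$ such that
\begin{itemize}
\item $Z=0$ on $\{F\le c/2\}$, and $dF(Z)\le0$ elsewhere;
\item $dF(Z)\le-\eta$ on $\{3c/4\le F\le L,\ D\le RL+1\}$.
\end{itemize}
Let $C$ be a Lipschitz constant of $D$. Choose $c'$ with $c<c'<\min(L,c+\eta/C)$. By Lemma \ref{lem:delay} we can move the ball into $\{F\le c',\ D\le RL\}$. Flow it along $Z$ for time $1/C$. It stays in $\{D\le RL+1\}$, so at the end
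$$\max F\le\max(3c/4,\ c'-\eta/C)<c,$$
a contradiction.

Thus $c=0$. Lemma \ref{lem:delay} now moves the ball into $\{D<\eps\}$, and Lemma \ref{lem:PS2} moves it into $\Def$. So $\Def$ is non-empty, and its inclusion into $\Teich(B)$ is a weak homotopy equivalence. Being a manifold, $\Def$ is contractible.
\end{proof}

\section{Maps with periodic critical points}\label{sec:examples}

\subsection{Period $n$ curves}

\begin{corollary}
Let $f$ be a rational map of degree $d\ge2$ with exactly two critical points. Suppose that one of them lies in a cycle $A$ of length $n\ge4$, and that the other has image $v\notin A$. Then $\Def(f,A,A\cup\{v\})$ is a disjoint union of infinitely many disks.
\end{corollary}

\begin{proof}
Bartholdi \cite{Ba} proved that all marked branched covers with this portrait are combinatorially equivalent. By Theorem A it is enough to construct one that has an obstruction.

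Let $g(z)=z^d$, $b_1=0$ and $v=\infty$. Let $\Omega\subset\C\setminus\{0\}$ be a closed round disk, and $\Omega'$ a component of $g^{-1}(\Omega)$. Choose further distinct points $b_j\in\C$, $j\in\mathbb Z/n$, with $b_3\notin\Omega$ and with $b_j$ in the interior of $\Omega$ for $j\ne1,3$. Choose $a_j\in g^{-1}(b_{j+1})$ so that $a_j\in\Omega'$ exactly when $j=1,3$. There is an orientation-preserving homeomorphism $h$ with $h(b_j)=a_j$ that maps $\chat\setminus\Omega$ onto the interior of $\Omega'$.

The cover $g\circ h$ has the required portrait and maps $\partial\Omega$ homeomorphically to itself. This curve separates $b_1,b_3$ from the other $n-2\ge2$ points of the cycle, so it is a Levy cycle.
\end{proof}

\subsection{Polynomials}

\begin{corollary}
Suppose that $\infty\in A$, $f^{-1}(\infty)=\{\infty\}$, $f(A)\subset A$, and that every cycle in $A$ contains a critical point. Then $\Def(f,A,B)$ is non-empty and contractible.
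\end{corollary}

For $A=B$ this is the theorem of Berstein and Levy, and the end of the proof follows their idea.

\begin{proof}
Suppose that $\Lambda$ is an obstruction. For $a\in A$ let $h(a)$ be the infimum of the $i_*\Lambda$-measures of arcs from $a$ to $\infty$. It can equally be computed with $\Lambda$ or with $\Lambda'$. Let $m=\deg_af$. An arc from $f(a)$ to $\infty$ has $m$ lifts from $a$ to $\infty$. By condition (2) and the Cauchy--Schwarz inequality, their total $\Lambda'$-measure is at most $\sqrt m$ times the $\Lambda$-measure of the arc. So $h(a)\le h(f(a))/\sqrt m$, and therefore $h\equiv0$. In particular, $\Lambda$ and $\Lambda'$ have no closed leaves.

By condition (1), each component $\Lambda_0$ of $\Lambda$ then agrees relative to $A$ with a component $\Lambda_0'$ of $\Lambda'$, which covers a component $\Lambda_1$ of $\Lambda$. Consider a cycle of the map $\Lambda_0\mapsto\Lambda_1$. For each component, its complementary region that contains $\infty$ is an ideal polygon. The number of sides of this polygon is unchanged by $i_*$.

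Let $U$ be the complement of a slightly smaller disk in the polygon of $\Lambda_1$, containing all its marked points. Preimages of disks that avoid $\infty$ are unions of disks. So the component $U'$ of $f^{-1}(U)$ that contains $\Lambda_0'$ is a disk, and $\Lambda_0'$ is the whole preimage of $\Lambda_1$ in $U'$. Hence the polygon of $\Lambda_0$ has $\deg f|_{U'}$ times as many sides as that of $\Lambda_1$. Along the cycle all these degrees must be $1$. The points of $A$ in the disks $U'$ thus form a non-empty forward invariant set without critical points, a contradiction. Now apply Theorem B.
\end{proof}

\section{Non-contractible components}\label{sec:higher}

Let there be $k\ge2$ free points $v_1,\dots,v_k$. The walls below have codimension $k$, and we construct $(k-1)$-spheres in $\Def$ that link them. Put $I=[0,2\pi]^k$.

\subsection{A linking criterion}
Let $t\colon I\to(\C\setminus\{0,1\})^k$ be continuous. Suppose that it meets $(0,1)^k$ at exactly one point of $I$, that this point is interior, and that the intersection is transverse. Fix a union $\Gamma$ of round circles that bound disjoint closed disks in $\C$.

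\begin{lemma}\label{lem:link}
Suppose that for each small $\eps>0$ we have a triple $(f,A,B)$ and a continuous map $\Phi\colon I\to\Teich(B)$ with $\Phi(\partial I)\subset\Def$, given by a motion of the marked points in $\chat\setminus\Gamma$. Assume that
\begin{enumerate}
\item $\Gamma$ is a Levy cycle, each of its disks contains exactly two points of $A$, and some point of $A$ lies outside the disks;
\item each $v_j$ lies in one of the disks, together with points $a_j,a_j'\in A$;
\item as $\eps\to0$, the marked points in each disk tend to its center and $(v_j-a_j)/(a'_j-a_j)\to t_j$, uniformly on $I$.
\end{enumerate}
Then, for small $\eps$, the class of $\Phi|_{\partial I}$ in $H_{k-1}(\Def;\mathbb Q)$ is non-zero.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the sum of the curves of $\Gamma$, and $K$ its wall. For $x\in\Teich(A)$, the differential $q_x(i_*\Lambda)$ has one cylinder of height $1$ for each curve. The inner boundary of this cylinder is a tree whose ends are poles, so it is an arc joining the two marked points. The union of the cylinder and the arc is mapped conformally onto an ellipse with foci $0$ and $1$, the arc going to $[0,1]$. These maps depend continuously on $x$.

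Let $U$ be the open set of those $\tau$ for which the middle circles of the cylinders on $i_*\tau$ avoid the free points and represent $\Gamma$ relative to $B$. For $\tau\in U$ let $\zeta_j$ be the position of $v_j$ in the ellipse, normalized by $a_j\mapsto0$, $a_j'\mapsto1$. Then $K\subset U$ and $K=\zeta^{-1}((0,1)^k)$. The Thom class of the closed submanifold $(0,1)^k\subset(\C\setminus\{0,1\})^k$ pulls back to a class
$$\nu\in H^k(U,U\setminus K)=H^k(\Teich(B),\Teich(B)\setminus K).$$

On $\Phi(I)$ the curves of $\Gamma$ have disjoint round collars whose moduli tend to infinity. By the Dirichlet principle the area of $q_x(i_*\Lambda)$ tends to zero, so the ellipses exhaust $\C$. Compose the inverse of the map onto the ellipse with $z\mapsto(z-a_j)/(a'_j-a_j)$. The result is univalent, fixes $0$ and $1$, and omits a point that tends to $\infty$. It therefore converges to the identity.

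It follows that $\Phi(I)\subset U$ for small $\eps$, and that $\zeta\circ\Phi\to t$ uniformly. So $\nu$ takes the value $\pm1$ on $\Phi$. As $\Teich(B)$ is contractible, $\Phi|_{\partial I}$ is non-zero in the rational homology of $\Teich(B)\setminus K$. This set contains $\Def$ by Lemma \ref{lem:wall}.
\end{proof}

Our spheres are versions of the Pochhammer cycle. Choose continuous functions $\psi_j\colon I\to[0,1]$ such that $\psi_j=0$ for $\theta_j\in[\pi/4,7\pi/4]$ and $\sum\psi_j=1$ on $\partial I$. For a small fixed $\eta>0$ put
$$s_j(\theta)=\eta e^{i\theta_j}+\psi_j(\theta)\Big(1-\eta\sum_me^{i\theta_m}\Big).$$
If $\psi_j>0$, then $\re s_j>0$. So $s_j$ never vanishes, and $s_j=\eta e^{i\theta_j}$ wherever $\re s_j\le0$. Also, $s_j$ is within $O(\eta)$ of $[0,1]$, and $\sum s_j=1$ on $\partial I$.

In both examples below we choose rational maps depending continuously on $\theta\in I$, such that condition (3) holds on $\partial I$. We extend the ratios in (3) from $\partial I$ to continuous functions on $I$ that converge uniformly to $t$. For $\theta\in I$ we take the points of $A$ from the rational map, and place the free points according to the extended ratios. This gives a map $I\to\Mod(B)$. We let $f$ be the rational map at a corner of $I$, and $\Phi$ the lift that has the identity marking there. Since $\partial I$ is connected and parametrizes marked rational maps, $\Phi(\partial I)\subset\Def(f,A,B)$.

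\subsection{Quadratic rational maps}
For $f(z)=(z^2-a)/(z^2-b)$, with critical points $0$ and $\infty$, put
$$A=\{f(0),f^2(0),f^3(0),f(\infty),f^2(\infty)\},\qquad B=A\cup\{f^4(0),f^3(\infty)\}.$$

\begin{theorem}\label{thm:quad}
If these seven points are distinct, then no component of $\Def(f,A,B)$ is simply connected. In fact, each has $H_1(\,\cdot\,;\mathbb Q)\neq0$.
\end{theorem}

\begin{proof}
Every rational map in the deformation space is conjugate to one of this form. The parameters for which the seven points are distinct form a Zariski open, hence connected, subset of $\C^2$. So every component of $\Def$ contains a point over each such parameter, and the construction below can be started in any component.

We work near $(a,b)=(2,0)$. The map $1-2/z^2$ has the orbit $0\mapsto\infty\mapsto1\mapsto-1$, and $-1$ is fixed with multiplier $-4$. Let $\alpha$ be the nearby fixed point of $f$, and put $x=f^3(0)$, $y=f^2(\infty)=f(1)$. At $(2,0)$ we have $\partial_a(y-\alpha)=-4/5$. Since
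$$f^2(0)-1=-\frac{b^2(a-b)}{a^2-b^3},$$
the difference $y-x$ is $b^2$ times a unit. Hence $x-\alpha$ and a square root of $y-x$ are local coordinates.

Put $t_j=1+3s_j$ for $j=1,2$. Then $t_j\in(0,1)$ only for $\theta_j=\pi$, so $t$ is as required in Lemma \ref{lem:link}. On $\partial I$ we have $t_1+t_2=5$. Choose the parameters so that $\sqrt{y-x}=\sqrt\eps$ and $x-\alpha=-\eps t_1/5$. Then, on $\partial I$,
$$\frac{f(x)-x}{y-x}\to t_1,\qquad \frac{f(y)-y}{x-y}\to5-t_1=t_2.$$
We take $v_1=f(x)$ and $v_2=f(y)$, with $(a_1,a_1')=(x,y)$ and $(a_2,a_2')=(y,x)$. The free points remain distinct over all of $I$, because $t_1+t_2\ne1$ there.

A small circle around $-1$ has a preimage of degree one that surrounds $x$, $y$ and is isotopic to it relative to $A$. So it is a Levy cycle, and Lemma \ref{lem:link} applies.
\end{proof}

\subsection{Higher dimensions}

\begin{theorem}\label{thm:high}
For each $k\ge2$ there is a polynomial $f$ with postcritical sets $A\subset B$ such that $\#B-\#A=k$ and $H_{k-1}(\Def(f,A,B);\mathbb Q)\ne0$.
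\end{theorem}

\begin{proof}
Let $\omega=e^{2\pi i/k}$, and let $\beta\ne1$ be a root of $\beta^{k+1}-(k+1)\beta+k$. Put $a=(k+1)\omega\beta/k$ and $p(z)=z^{k+1}+az$. The finite critical points of $p$ are simple. They satisfy $p(c)=\omega\beta c$ and $p(c)^k=\omega-a$. On the set $\{z^k=\omega-a\}$ the map $p$ is multiplication by $\omega$. So the finite critical values form a cycle $\alpha_1\mapsto\dots\mapsto\alpha_k\mapsto\alpha_1$. It contains no critical point, since $\beta\ne1$. As $p$ is postcritically finite, the cycle is repelling.

Let $f_0=p^{\circ(k+1)}$, and let $d$ be its degree. It has the same cycle and simple finite critical points. Each such point $c$ maps to some $\alpha_{j(c)}$, and by symmetry each $\alpha_j$ is the image of at least two of them.

The functions $f(c)-\alpha_{j(c)}(f)$ are local coordinates near $f_0$ on the space of monic centered polynomials. Indeed, suppose that their derivatives vanish on $\dot f$. The velocities $\dot\alpha_j$ then define a tangent vector to $\Teich(\{\infty,\alpha_1,\dots,\alpha_k\})$ fixed by the derivative of the pull-back map. It is zero, because $\nabla$ is injective. After an infinitesimal affine conjugation all the $\dot\alpha_j$ vanish. Then $\dot f$ has degree at most $d$ and vanishes at the $d-1$ critical points and the $k$ points of the cycle. So the deformation is trivial.

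Choose one critical point $c_j$ over each $\alpha_j$. For small $u\in\C^k$ there is thus a polynomial $f_u$ that maps $c_j$ to $x_j=\alpha_j+u_j$, and maps all its other finite critical points to the cycle. Put $v_j=f_u(x_{j-1})$ and
$$A=\{\infty\}\cup\{\alpha_j,x_j:1\le j\le k\},\qquad B=A\cup\{v_1,\dots,v_k\}.$$
All these points are postcritical. Small circles around the points of the cycle of $f_0$ form a Levy cycle.

Let $\lambda_j=f_0'(\alpha_j)$ and $\lambda=\prod\lambda_j$, so that $\re\log\lambda>0$. Put $t_j=\exp(s_j\log\lambda)$. If $t_j\in(0,1]$, then $s_j=O(\eta)$, and so $s_j\log\lambda$ is real and negative. This happens only for $\theta_j=\pi-\arg\log\lambda$. Hence $t$ is as required in Lemma \ref{lem:link}, and $\prod t_j=\lambda$ on $\partial I$.

Choose $u_1=\eps$ and $u_j=\lambda_{j-1}u_{j-1}/t_j$ for $2\le j\le k$. Then
$$\frac{v_j-\alpha_j}{x_j-\alpha_j}=\frac{\lambda_{j-1}u_{j-1}}{u_j}\,(1+o(1)).$$
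This tends to $t_j$ for $j\ge2$. For $j=1$ it tends to $\lambda/(t_2\cdots t_k)$, which equals $t_1$ on $\partial I$. So Lemma \ref{lem:link} applies.
\end{proof}

Theorems \ref{thm:quad} and \ref{thm:high} prove Theorem C. In these examples, as in dimension one, the topology of $\Def$ is detected by the wall of an obstruction. We do not know whether this always happens.

\begin{question}\label{q}
Can a deformation space of dimension at least two be contractible if there is an obstruction?
\end{question}

\end{document}
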